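# Modular tensor categories attached to nilpotent orbits and noncommutative Springer resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a quantum group at a root of unity and an arbitrary nilpotent element $e$ of its Lie algebra we attach a finite ribbon tensor category. Its Müger center is the category of super vector spaces, and for even $e$ it splits off a modular tensor category. For $e=0$ this modular category consists of the modules over the small quantum group. For regular $e$ it is the Verlinde category.

We prove that the principal block is Koszul dual to the noncommutative Springer resolution of the Slodowy slice at $e$, and that the cohomology ring is the ring of functions on the nilpotent part of the slice. This answers a question of Bezrukavnikov and Mirković for all nilpotent elements.

**Contents**

0. Introduction
1. Tensor categories for nilpotent orbits: statements and preliminaries
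2. Tilting modules on the slice
3. Construction of the tensor category
4. Cohomology and the Müger center
5. Applications

Appendix A. Two actions of functions on the nilpotent cone

## 0. Introduction

Let $\mathfrak g$ be a simple complex Lie algebra with nilpotent cone $\mathcal N$. Bezrukavnikov and Mirković [BM] constructed a noncommutative resolution of $\mathcal N$. Its restriction to the Slodowy slice at a nilpotent $e$ is a Koszul algebra $\mathcal A_e$. This algebra governs the representations of $\mathfrak g$ in large characteristic with $p$-character $e$, and its simple modules give Lusztig's canonical basis in the K-theory of the Springer fiber.

For $e=0$ the Koszul dual algebra is a familiar object. It describes the principal block of the small quantum group [ABG] and, in large characteristic, of the restricted enveloping algebra [R]. In [BM, Remark 5.5.1] it is asked what the Koszul dual means for nonzero $e$.

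We show that it is always the principal block of a finite braided tensor category $\mathcal U_e$, built from the quantum group. There are two classical ways to get a modular category from a quantum group at a root of unity. One can semisimplify the tilting modules [An], which leads to the Reshetikhin–Turaev invariants. Or one can pass to the small quantum group, which leads to non-semisimple invariants [Ly]. These turn out to be the two extreme members of one family, indexed by nilpotent orbits.

The construction is short. The Ext groups between tilting modules over the small quantum group are graded equivariant modules over $\mathcal O(\mathcal N)$. We restrict them to the slice, regrade them by the Jacobson–Morozov cocharacter, and keep the part of degree zero. This gives a braided additive category.

The tilting modules supported on the closure of the orbit of $e$ form an ideal in it. By the work of Bezrukavnikov [B] they become semisimple $\mathcal A_e$-modules, and Koszulity of $\mathcal A_e$ puts all morphisms between them in degree zero. We then prove that this ideal is the category of projective objects in a rigid abelian category.

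Several parts of this picture have predecessors.

- Ostrik [O] related tensor ideals of tilting modules to cells, and hence to nilpotent orbits.
- Rebuilding an abelian tensor category from an ideal of would-be projective objects is the method of Benson, Etingof and Ostrik [BEO] and of Coulembier [C1].
- The Perron–Frobenius argument in 3.2 adapts one of Kildetoft, Mackaay, Mazorchuk and Zimmermann [KMMZ].
- Coulembier, Etingof and Ostrik [CEO] (see also [C2]) study abelian tensor categories attached to tensor ideals of quantum tilting modules. For distinguished $e$ these are finite categories, investigated by Ostrik and Utiralova [OU]. The idea of attaching braided categories to nilpotent orbits, and the expectation that Slodowy slices control them, belong to that line of work.

What we add is a finite category for every $e$, together with the determination of its regular blocks, its cohomology and its Müger center. We do not compute the singular blocks or the Frobenius–Perron dimensions, and we treat only odd roots of unity.

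Section 1 collects the results we quote and states the main theorem. Section 2 describes the ideal of future projective objects, and section 3 builds the tensor category. Section 4 finishes the proof of the theorem, and section 5 gives consequences. The appendix compares two actions of $\mathcal O(\mathcal N)$ on Ext groups.

### 0.1. Notations and conventions

Let $G$ be the adjoint group of $\mathfrak g$ and $\tilde{\mathcal N}\to\mathcal N$ the Springer resolution. Let $Q\subset\Lambda$ be the root and weight lattices, $W$ the Weyl group, and $W_{\rm aff}=W\ltimes Q$. We write ${}^fW$ for the set of minimal representatives of $W\backslash W_{\rm aff}$.

Fix an odd integer $\ell$ greater than the Coxeter number and prime to $|\Lambda/Q|$; in type $G_2$ we also take it prime to 3. Let $U$ be Lusztig's quantum group at a primitive $\ell$-th root of unity $q$, and let $u\subset U$ be the small quantum group.

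We write $\operatorname{Rep}U$ for the ribbon category of finite dimensional type 1 modules with weights in $Q$, and $\operatorname{Tilt}$ for the tilting modules in it. Modules with other weights occur only inside translation functors. For $V\in\operatorname{Rep}G$, the Frobenius pull-back $V^{\rm Fr}$ has trivial twist and trivial double braiding with every module. The dot action of $W_{\rm aff}$ is dilated by $\ell$. By a *block* we mean the summand of a category that corresponds to one orbit in $Q$.

Finite tensor categories are understood as in [EO]. An object is *transparent* if its double braiding with every object is the identity. The transparent objects form the *Müger center*. A finite ribbon category is *modular* if its Müger center is $\operatorname{Vec}$ (see [Sh]).

Fix a nilpotent $e$ with orbit $\mathbb O$, and an $\mathfrak{sl}_2$-triple $(e,h,f)$ with cocharacter $\phi$. Let $Z\subset G_e$ be the centralizer of the triple. The element $e$ is *even* if $\phi(-1)=1$. Put
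$$S=(e+\mathfrak g_f)\cap\mathcal N,\qquad \tilde S=S\times_{\mathcal N}\tilde{\mathcal N},$$
and let $\mathcal B_e$ be the Springer fiber. We have $S\cap\overline{\mathbb O}=\{e\}$. A closed $G$-stable subset of $\mathcal N$ meets $S$ if and only if it contains $e$.

We grade $\mathcal O(\mathcal N)$ by putting the linear functions in degree 2. In a graded $G$-module, a vector of degree $n$ and $\phi$-weight $k$ has *slice degree* $n+k$ and *parity* $n\bmod 2$. The slice degree descends to $\mathcal O(S)$, which is generated in slice degrees $\ge2$.

## 1. Tensor categories for nilpotent orbits: statements and preliminaries

### 1.1. Tilting modules

For $w\in{}^fW$ let $T_w$ be the indecomposable tilting module with highest weight $w\cdot0$. Let $\mathbb O_w$ be the nilpotent orbit that Lusztig's bijection attaches to the two-sided cell of $w$.

For a simple reflection $s\in W_{\rm aff}$ we have the self-adjoint wall-crossing functor on the principal block,
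$$\theta_s(N)=\operatorname{pr}_0\big(Y^*\otimes\operatorname{pr}_\mu(Y\otimes N)\big).$$
Here $\mu\in\Lambda$ lies on the $s$-wall of the fundamental alcove and on no other wall, and $Y$ is the indecomposable tilting module with extremal weight $\mu$. Translation functors and their adjunction maps commute with tensoring by Frobenius pull-backs.

Soergel's character formula [So] and the theorem of Lusztig and Xi on canonical cells [LX] give the following.

**(T1)** If $ys<y$, and in particular if $T_y$ is a summand of some $\theta_sT_w$, then $\theta_sT_y\cong T_y^{\oplus2}$.

**(T2)** Any two elements of $\{w\mid\mathbb O_w=\mathbb O\}$ are joined by a chain $w_0,w_1,\dots$ in this set such that each $T_{w_{j+1}}$ is a summand of $\theta_{s_j}T_{w_j}$ for some $s_j$.

### 1.2. Slice algebras

We use the following results of [BM], in characteristic zero.

**(S1)** [BM, 1.5, 5.3, 5.5 and section 6]. There is a graded algebra $\mathcal A_e$, finite over $\mathcal O(S)$, whose derived category of modules is $D^b(\operatorname{Coh}\tilde S)$, compatibly with the gradings. It is Koszul, with degree zero part $\bigoplus_{i\in I}\mathbb C\epsilon_i$, and $|I|=\dim H^*(\mathcal B_e)$. The sheaf $\mathcal O_{\tilde S}$ corresponds to a shift of $\mathcal A_e\epsilon_0$, for a distinguished index $0\in I$.

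Let $L_i$ be the simple module of degree zero attached to $i\in I$, and put
$$\kappa_e=\bigoplus_n\operatorname{Ext}^n_{\mathcal A_e}\Big(\bigoplus_i L_i,\bigoplus_i L_i\Big).$$
This is the Koszul dual algebra. Its $n$-th component has internal weight $-n$. The variety $\tilde S$ is symplectic of dimension $2\dim\mathcal B_e$, so Serre duality holds for the $L_i$ with trivial dualizing sheaf.

**(S2)** [BM, 6.2–6.4]. Consider the t-structure of [B] on $D^b(\operatorname{Coh}^G\tilde{\mathcal N})$. The simple objects of its heart with support $\overline{\mathbb O}$ in $\mathcal N$ correspond bijectively to the irreducible $G_e$-equivariant modules $M$ over the fiber at $e$ of the noncommutative resolution.

Such an object restricts on $\tilde S$ to $M$, placed in a cohomological degree that depends only on $\mathbb O$. For any graded lift of the object, $M$ is a direct sum of copies of the $L_i$, all with the same grading shift. The indices $i$ that occur form one $G_e$-orbit in $I$. Every $i$ occurs for some $M$, and the index $0$ is fixed by $G_e$.

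### 1.3. Quantum groups and coherent sheaves

**(Q1)** [ABG], [B]. There is a triangulated functor $\Phi$ from $D^b(\operatorname{Coh}^{G\times\mathbb G_m}\tilde{\mathcal N})$ to the derived category of the principal block of $\operatorname{Rep}U$. It is compatible with the actions of $\operatorname{Rep}G$, sends $\mathcal O$ to $\mathbf 1$, and induces isomorphisms
$$\bigoplus_{i+j=n}\operatorname{Ext}^i_G(\mathcal F,\mathcal F')_j\;\cong\;\operatorname{Ext}^n_U(\Phi\mathcal F,\Phi\mathcal F').$$
Here $j$ is the weight of $\mathbb G_m$, which acts on linear functions with weight 2.

**(Q2)** [B], [AB]. We have $T_w\cong\Phi(E_w)$, where the $E_w$ are graded lifts of the simple objects of the heart in (S2), each occurring once. The support of $E_w$ in $\mathcal N$ is $\overline{\mathbb O}_w$. If $w$ is minimal in $WwW$, then $R\Gamma(E_w)$ also has support $\overline{\mathbb O}_w$.

For $M,N\in D^b(\operatorname{Rep}U)$ put
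$$\mathbb E^n(M,N)=\operatorname{Ext}^n_U\big(M,N\otimes\mathcal O(G)^{\rm Fr}\big)=\operatorname{Ext}^n_u(M,N),\qquad \mathbb E=\bigoplus_n\mathbb E^n .$$
These graded $G$-modules carry composition and tensor products. By (Q1) we have isomorphisms, compatible with composition,
$$\mathbb E^n(\Phi\mathcal F,\Phi\mathcal F')\cong\bigoplus_{i+j=n}\operatorname{Ext}^i_{\tilde{\mathcal N}}(\mathcal F,\mathcal F')_j. \tag{1}$$

In particular $\mathbb E(\mathbf 1,\mathbf 1)=\mathcal O(\mathcal N)$, as in [GK]. This ring acts on every $\mathbb E(M,N)$ by tensor product. Since the category is braided, composition and tensor product are bilinear over it. The *support* of $M$ is the support of the module $\mathbb E(M,M)$.

### 1.4. Restriction to the slice

Define
$$\mathbb E_e(M,N)=\mathbb E(M,N)\otimes_{\mathcal O(\mathcal N)}\mathcal O(S).$$
This space is graded by slice degree and by parity. Duals and translation functors give the usual adjunction isomorphisms for $\mathbb E_e$, and these preserve both gradings.

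**1.4.1. The category $\mathcal T_e$.** Take the objects $T[k]\in D^b(\operatorname{Rep}U)$ with $T\in\operatorname{Tilt}$ and $k\in\mathbb Z$. Define a morphism $T[k]\to T'[k']$ to be an element of $\mathbb E_e(T,T')$ of slice degree $0$ and parity $k'-k$.

Such a morphism is represented by classes of even degree between the complexes $T[k]$ and $T'[k']$. So the ribbon structure of $D^b(\operatorname{Rep}U)$ passes to this category without further signs. Let $\mathcal T_e$ be its additive Karoubi envelope. There is a ribbon functor $\operatorname{Tilt}\to\mathcal T_e$.

The object $\Pi=\mathbf 1[1]$ is transparent, satisfies $\Pi^{\otimes2}\cong\mathbf 1$, and has self-braiding $-1$. It generates a copy of $\operatorname{sVec}$.

The right side of (1) carries a second action of $\mathcal O(\mathcal N)$, by multiplication by functions. We do not need to know that the two actions coincide. The following substitute is proved in Appendix A.

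**1.4.2. Proposition.** *(a) The support of $T_w$ is $\overline{\mathbb O}_w$.*

*(b) Let $E$ be a finite direct sum of objects $E_w$ with $\mathbb O_w=\mathbb O$, and let $P=\Phi(E)$. There is an isomorphism of algebras*
$$\mathbb E_e(P,P)\cong\operatorname{Ext}^*_{\tilde S}(E|_{\tilde S},E|_{\tilde S})$$
*which matches the projectors to the summands. For every $\mathcal F$ there are compatible isomorphisms of modules*
$$\mathbb E_e(\Phi\mathcal F,P)\cong\operatorname{Ext}^*_{\tilde S}(\mathcal F|_{\tilde S},E|_{\tilde S}),\qquad \mathbb E_e(P,\Phi\mathcal F)\cong\operatorname{Ext}^*_{\tilde S}(E|_{\tilde S},\mathcal F|_{\tilde S}).$$
*The slice degree corresponds to the cohomological degree plus the internal weight. The parity corresponds to the parity of $i+j$ in (1).*

### 1.5. The main result

**1.5.1. Theorem.** *For every nilpotent $e\in\mathfrak g$ there are a finite ribbon tensor category $\mathcal U_e$ and a ribbon functor $F_e:\mathcal T_e\to\mathcal U_e$ with the following properties.*

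*(a) We have $F_e(T_w)\ne0$ if and only if $e\in\overline{\mathbb O}_w$. The object $F_e(T_w)$ is projective if $\mathbb O_w=\mathbb O$. Every indecomposable projective object is a summand of $F_e(T)$ or of $\Pi\otimes F_e(T)$ for some $T\in\operatorname{Tilt}$.*

*(b) Every regular block of $\mathcal U_e$ is equivalent to the category of finite dimensional $\mathbb Z/2$-graded right modules over $\kappa_e$. The $\mathbb Z/2$-grading of $\kappa_e$ is its Koszul grading modulo 2.*

*(c) There is an isomorphism of graded algebras*
$$\bigoplus_n\operatorname{Ext}^n_{\mathcal U_e}(\mathbf 1,\Pi^{\otimes n})\cong\mathcal O(S),$$
*and $\operatorname{Ext}^n(\mathbf 1,\Pi^{\otimes(n+1)})=0$ for all $n$. For all objects $N$ and $N'$, the module $\operatorname{Ext}^*(N,N'\oplus\Pi\otimes N')$ is finitely generated over this algebra.*

*(d) The Müger center of $\mathcal U_e$ is the category $\operatorname{sVec}$ generated by $\Pi$.*

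*(e) If $e$ is even, then $\mathcal U_e=\mathcal U_e^+\boxtimes\operatorname{sVec}$, where $\mathcal U_e^+$ is a modular tensor category containing $F_e(\operatorname{Tilt})$. Its regular blocks are equivalent to the category of finite dimensional right $\kappa_e$-modules, and its cohomology ring is $\mathcal O(S)$.*

The proof occupies sections 2–4.

## 2. Tilting modules on the slice

Let $\mathcal J\subset\operatorname{Tilt}$ consist of the modules with support in $\overline{\mathbb O}$. A function that annihilates $\operatorname{id}_P$ also annihilates $\operatorname{id}_{P^*}$ and $\operatorname{id}_{T\otimes P}$. Hence $\mathcal J$ is closed under duals, under summands, and under tensoring with tilting modules.

Let $\mathcal P\subset\mathcal T_e$ be the additive subcategory generated by the summands of the objects $P[k]$ with $P\in\mathcal J$. It is a tensor ideal, closed under duals. Since $\mathbb E$ vanishes between different blocks, $\mathcal P$ is the direct sum of its blocks.

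By 1.4.2(a), the module $T_w$ becomes zero in $\mathcal T_e$ unless $e\in\overline{\mathbb O}_w$. So the principal block of $\mathcal P$ is generated by the $T_w$ with $\mathbb O_w=\mathbb O$.

### 2.1. Proposition

*(a) For $T\in\operatorname{Tilt}$ and $P\in\mathcal J$, the spaces $\mathbb E_e(T,P)$ and $\mathbb E_e(P,T)$ are finite dimensional and lie in slice degree zero.*

*(b) Every regular block of $\mathcal P$ is equivalent to the category of finitely generated $\mathbb Z/2$-graded projective right $\kappa_e$-modules. Tensoring with $\Pi$ corresponds to changing the parity.*

*(c) There is an indecomposable $P_0\in\mathcal P$, attached to the index $0\in I$, with $\dim\operatorname{Hom}(\mathbf 1,P_0)=1$. For every other indecomposable $P\in\mathcal P$ we have $\operatorname{Hom}(\mathbf 1,P)=0$. The same statement holds for $\operatorname{Hom}(-,\mathbf 1)$, with $P_0$ replaced by $\Pi^{\otimes\varepsilon}\otimes P_0$ for some $\varepsilon\in\{0,1\}$.*

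*(d) The category $\mathcal P$ has finitely many indecomposable objects.*

*Proof.* In this proof $w$ and $y$ run over the elements with $\mathbb O_w=\mathbb O_y=\mathbb O$.

*Step 1: the grading shifts agree.* By (S2), the restriction $E_w|_{\tilde S}$ is a sum of modules $L_i$ with a common grading shift, placed in a cohomological degree independent of $w$. By Koszulity and 1.4.2(b), there are integers $m(w)$ such that $\mathbb E_e(T_y,T_w)$ lies in slice degree $m(w)-m(y)$.

The sheaf $\mathcal O_{\tilde S}$ corresponds to a projective module. Hence $\mathbb E_e(\mathbf 1,T_w)$ is the multiplicity space of $L_0$ in $E_w|_{\tilde S}$. It lies in slice degree $m(w)+c$, for a constant $c$.

Suppose that $T_y$ is a summand of $\theta_sT_w$. Its inclusion is a nonzero element of slice degree zero in
$$\mathbb E_e(T_y,\theta_sT_w)\cong\mathbb E_e(\theta_sT_y,T_w)\cong\mathbb E_e(T_y,T_w)^{\oplus2},$$
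where the second isomorphism is (T1). Therefore $m(y)=m(w)$. By (T2), the function $m$ is constant.

*Step 2: proof of (a).* By Step 1, the spaces $\mathbb E_e(\mathbf 1,P)$ for $P\in\mathcal J$ are finite dimensional and all lie in one and the same slice degree. This degree is zero, because $\mathbb E_e(\mathbf 1,T_w^*\otimes T_w)=\mathbb E_e(T_w,T_w)$ contains the identity, which is nonzero. Now use
$$\mathbb E_e(T,P)=\mathbb E_e(\mathbf 1,T^*\otimes P),\qquad \mathbb E_e(P,T)=\mathbb E_e(\mathbf 1,P^*\otimes T).$$

*Step 3: proof of (b).* Choose $E$ as in 1.4.2(b) such that $E|_{\tilde S}$ contains every $L_i$. The algebra $\mathbb E_e(P,P)$ is then Morita equivalent to $\kappa_e$, and it lies in slice degree zero. Enlarging $E$ does not change the Morita class.

It remains to identify the parity. The element $-1\in\mathbb G_m$ acts trivially on $\tilde{\mathcal N}$, so it acts on $E_w$ by a sign $(-1)^{a(w)}$. Thus the weight $j$ in (1), for the pair $(E_y,E_w)$, is congruent to $a(y)+a(w)$ modulo 2. After replacing each $T_w$ by $T_w[a(w)]$, the parity becomes the cohomological degree $i$ modulo 2. This is the Koszul grading modulo 2.

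This proves (b) for the principal block. Translation functors identify it with the other regular blocks.

*Step 4: proof of (c) and (d).* Only the principal block contributes to (c). By Step 1, $\mathbb E_e(\mathbf 1,-)$ corresponds under Morita equivalence to the one dimensional $\kappa_e$-module at the index $0$. By Serre duality on $\tilde S$, so does $\mathbb E_e(-,\mathbf 1)$. Together with (a), this gives (c).

Let $\mu\in Q$ lie in the closed fundamental alcove. The translation functors between the blocks of $0$ and $\mu$ are summands of tensoring with objects of $\operatorname{Tilt}$. Translating a tilting module from $\mu$ to $0$ and back gives a nonzero multiple of it, as one sees on characters. Hence every indecomposable object in the $\mu$-block of $\mathcal P$ is a summand of the translate of an indecomposable object in the principal block. There are finitely many blocks, so (d) follows from (b). $\square$

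## 3. Construction of the tensor category

Let $\mathcal U_e$ be the category of contravariant linear functors from $\mathcal P$ to finite dimensional vector spaces. By Proposition 2.1, it is the category of modules over a finite dimensional algebra. Put
$$F_e(T)=\operatorname{Hom}(-,T)|_{\mathcal P}.$$
This functor identifies $\mathcal P$ with the projective objects of $\mathcal U_e$.

The category $\mathcal T_e$ acts on $\mathcal U_e$ by the exact functors
$$(T\otimes N)(P)=N(T^*\otimes P),$$
and $T\otimes F_e(T')=F_e(T\otimes T')$. Let $X$ be the direct sum of all the indecomposable objects of $\mathcal P$.

### 3.1. Lemma

*(a) The injective objects of $\mathcal U_e$ are projective.*

*(b) Let $g:\mathbf 1\to R$ be a nonzero morphism with $R\in\mathcal P$. Then $\operatorname{id}_P\otimes g$ is a split monomorphism for every $P\in\mathcal P$.*

*(c) For every nonzero $N\in\mathcal U_e$, the object $X\otimes N$ has a nonzero projective summand.*

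*Proof.* (a) By 2.1(c), the functors $\operatorname{Hom}(\mathbf 1,-)$ and $\operatorname{Hom}(-,\Pi^{\otimes\varepsilon})$ on $\mathcal P$ are the simple covariant and the simple contravariant functor attached to $P_0$. They are therefore dual to each other. This gives isomorphisms, natural in $P'$,
$$\operatorname{Hom}(P,P')^*=\operatorname{Hom}(\mathbf 1,P^*\otimes P')^*\cong\operatorname{Hom}(P^*\otimes P',\Pi^{\otimes\varepsilon})=\operatorname{Hom}(P',\Pi^{\otimes\varepsilon}\otimes P).$$
The functors $\operatorname{Hom}(P,-)^*$ are exactly the injective objects of $\mathcal U_e$, and we have just shown that they are representable.

(b) Let $\iota$ span $\operatorname{Hom}(\mathbf 1,P_0)$. By 2.1(c), every nonzero morphism from $\mathbf 1$ to an object of $\mathcal P$ is $\iota$ followed by a split monomorphism.

This applies to $g$. For $P\neq0$ it also applies to the coevaluation $\mathbf 1\to P^*\otimes P$. The tensor product of $\operatorname{id}_P$ with the coevaluation is a split monomorphism, by the duality axiom. Hence so is $\operatorname{id}_P\otimes\iota$, and hence so is $\operatorname{id}_P\otimes g$.

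(c) By (a), $N$ is the image of a nonzero morphism $f:R\to R'$ in $\mathcal P$. The adjoint morphism $\mathbf 1\to R^*\otimes R'$ is nonzero and factors through $\operatorname{id}_{R^*}\otimes f$. By (b), the morphism $\operatorname{id}_{P\otimes R^*}\otimes f$ does not lie in the radical of $\mathcal P$ when $P\ne0$.

Since $P\otimes R^*$ is a sum of summands of $X$, the morphism $\operatorname{id}_X\otimes f$ does not lie in the radical either. So it restricts to an isomorphism between some nonzero summands of its source and target. Its image $X\otimes N$ then has such a summand. $\square$

### 3.2. Proposition

*For $P\in\mathcal P$ and $N\in\mathcal U_e$, the object $P\otimes N$ is projective.*

*Proof.* Let $R_1,\dots,R_n$ be the indecomposable objects of $\mathcal P$. By 3.1(b), $R_a$ is a summand of $R_a\otimes R_b^*\otimes R_b$, and hence of $X\otimes R_b$. So multiplication by $X$ on the split Grothendieck group of $\mathcal P$ has a matrix with positive entries.

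By the Perron–Frobenius theorem there are real numbers $r_a>0$ and $\lambda>0$ such that
$$\sum_a r_a[X\otimes R_a]=\lambda\sum_a r_a[R_a]. \tag{2}$$
Put
$$\delta(N)=\sum_ar_a\operatorname{length}(R_a\otimes N).$$
By 3.1(c), we have $\delta(N)>0$ for $N\ne0$. By (2) and the braiding, $\delta(X\otimes N)=\lambda\,\delta(N)$.

Write $N$ as the direct sum of a projective object and an object $N^\circ$ with no projective summand. Put $\nu(N)=\delta(N^\circ)$; this function is additive on direct sums. Tensoring with $X$ preserves projective objects, so
$$\nu(X\otimes N)=\nu(X\otimes N^\circ)\le\delta(X\otimes N^\circ)=\lambda\,\nu(N). \tag{3}$$
By 3.1(c), the inequality is strict unless $N^\circ=0$.

On the other hand, (2) gives
$$\sum_ar_a\,\nu(X\otimes R_a\otimes N)=\lambda\sum_ar_a\,\nu(R_a\otimes N).$$
Therefore (3) is an equality for each of the objects $R_a\otimes N$, and all of them are projective. $\square$

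### 3.3. The tensor structure

The tensor product of $\mathcal P$ extends uniquely to a bifunctor on $\mathcal U_e$ that is right exact in each variable. The associativity constraint, the braiding and the twist extend with it. When one factor lies in $\mathcal P$, this bifunctor is the action defined above.

Let $T\in\mathcal T_e$ and $P\in\mathcal P$. Apply the exact functor $P\otimes-$ to a projective presentation of $F_e(T)$. This gives $F_e(T)\otimes P\cong T\otimes P$. By right exactness, $F_e(T)\otimes N\cong T\otimes N$ for every $N$. Thus $F_e(\mathbf 1)$ is a unit object, and $F_e$ is a braided monoidal functor preserving the twist. The unit is simple by 2.1(c).

The tensor product is exact. Indeed, by Proposition 3.2, the functor $X\otimes-$ turns a short exact sequence into a split one. A split sequence stays exact after tensoring with any object. Finally, $X\otimes-$ is exact, and it is faithful by 3.1(c), so it detects exactness.

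Every object of $\mathcal U_e$ is the cokernel of a morphism between objects of $\mathcal P$, and these objects have duals. Since the tensor product is exact, the kernel of the dual morphism is a dual of the cokernel. The twist is compatible with duals on $\mathcal P$, hence everywhere.

We conclude that $\mathcal U_e$ is a finite ribbon tensor category.

### 3.4. Proof of Theorem 1.5.1(a) and (b)

Part (b) is Proposition 2.1(b). In part (a), it only remains to show that $F_e(T_w)\ne0$ when $e\in\overline{\mathbb O}_w$.

In this case $E_w|_{\tilde S}$ is a nonzero bounded complex of finitely generated graded $\mathcal A_e$-modules. So it has a nonzero Ext to some $L_i$. By 1.4.2(b), $\mathbb E_e(T_w,P)\ne0$ for some $P\in\mathcal J$. By 2.1(a), this space lies in slice degree zero.

Hence $T_w^*\otimes P$ is a nonzero object of $\mathcal P$. It equals $F_e(T_w)^*\otimes P$, so $F_e(T_w)\ne0$. $\square$

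## 4. Cohomology and the Müger center

### 4.1. Proof of Theorem 1.5.1(c)

By 2.1(c), the objects $\mathbf 1$ and $\Pi$ are the two simple $\mathbb Z/2$-graded $\kappa_e$-modules at the index $0$. By Koszul duality [BGS], the Ext algebra of the simple $\kappa_e$-modules is $\mathcal A_e$, up to passing to the opposite algebra. Its $n$-th component has parity $n$. Therefore
$$\bigoplus_n\operatorname{Ext}^n(\mathbf 1,\Pi^{\otimes n})\cong\epsilon_0\mathcal A_e\epsilon_0=\Gamma(\tilde S,\mathcal O)=\mathcal O(S),$$
and the Ext groups of the other parity vanish.

The algebra $\mathcal A_e$ is finite over $\mathcal O(S)$. So $\operatorname{Ext}^*(\mathbf 1,L\oplus\Pi\otimes L)$ is a finitely generated module for every simple object $L$. By induction on the length, the same holds for every object, and in particular for $N^*\otimes N'$. $\square$

### 4.2. Central characters

For $V\in\operatorname{Tilt}$, let $c_V$ be the natural endomorphism of the identity functor given by the partial trace over $V$ of the double braiding with $V$. It is defined on $\mathcal U_e$, and also on $U$-modules with weights in $\Lambda$.

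On the block of $\lambda$, its only eigenvalue is
$$\sum_{\nu}\dim V_\nu\;q^{2(\lambda+\rho,\nu)}.$$
Tilting characters span $\mathbb Z[Q]^W$, and $\ell$ is prime to $2$, to the squared root lengths and to $|\Lambda/Q|$. So these eigenvalues separate the $W_{\rm aff}$-orbits inside any one coset of $Q$ in $\Lambda$. The block projections are thus projections to generalized eigenspaces of the operators $c_V$.

The functors $\theta_s$ extend from $\mathcal P$ to exact self-adjoint functors on the principal block of $\mathcal U_e$.

**4.2.1. Lemma.** *A transparent object $N\in\mathcal U_e$ lies in the principal block. It is annihilated by $\theta_s$ for every simple reflection $s$ of the finite Weyl group.*

*Proof.* The operator $c_V$ acts on $N$ by the same scalar as on $\mathbf 1$. This gives the first claim.

Take $Y$ and $\mu$ as in 1.1. For a $U$-module $N'$, consider the operator $\operatorname{id}_{Y^*}\otimes c_V$ on $Y^*\otimes(Y\otimes N')$. It is a composof three maps:

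1. a morphism $Y^*\otimes Y\to A\otimes V$, tensored with $N'$, where $A=Y^*\otimes V^*\otimes Y$;
2. the double braiding of $V$ with $N'$;
3. a morphism $A\otimes V\to Y^*\otimes Y$, tensored with $N'$.

The modules $Y^*\otimes Y$ and $A$ belong to $\operatorname{Tilt}$. So the same formula defines a natural operator for every $N'\in\mathcal U_e$.

Let $\Theta(N')\subset(Y^*\otimes Y)\otimes N'$ be the joint generalized eigenspace of these operators that corresponds to $\mu$. The functor $\Theta$ is exact. On the principal block we have $\theta_s=\operatorname{pr}_0\Theta$, because this holds on projective objects.

For transparent $N$, the second map is the identity, so $\Theta(N)=\Theta(\mathbf 1)\otimes N$. But $\Theta(\mathbf 1)$ is the image of $Y^*\otimes\operatorname{pr}_\mu(Y)$. This module is zero, since translation to a wall of the dominant chamber kills the trivial module. $\square$

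### 4.3. Proof of Theorem 1.5.1(d)

Let $N$ be a simple transparent object. By Lemma 4.2.1, its projective cover is a summand of $T_w[k]$ for some $w$ with $\mathbb O_w=\mathbb O$.

Suppose that $ws<w$ for a finite simple reflection $s$. Then (T1) gives
$$\operatorname{Hom}(T_w[k],N)^{\oplus2}=\operatorname{Hom}(\theta_sT_w[k],N)=\operatorname{Hom}(T_w[k],\theta_sN)=0,$$
a contradiction. So $w$ is minimal in $WwW$.

By (Q2), the support of $R\Gamma(E_w)$ contains $e$. This means that $L_0$ occurs in $E_w|_{\tilde S}$. By (S2), no other $L_i$ occurs. Thus the projective cover of $N$ is $P_0$ or $\Pi\otimes P_0$, and $N$ is $\mathbf 1$ or $\Pi$.

Subquotients of transparent objects are transparent, so every transparent object is an iterated extension of $\mathbf 1$ and $\Pi$. Since $\mathcal O(S)$ vanishes in degree 1, part (c) shows that all such extensions split. $\square$

### 4.4. Proof of Theorem 1.5.1(e)

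Let $e$ be even. Then all $\phi$-weights in $G$-modules are even, so an element of slice degree zero has even parity. Hence there are no nonzero morphisms between $T$ and $\Pi\otimes T'$ in $\mathcal T_e$, for $T,T'\in\operatorname{Tilt}$.

It follows that $\mathcal P=\mathcal P^+\oplus(\Pi\otimes\mathcal P^+)$, where $\mathcal P^+$ is generated by the summands of the objects of $\mathcal J$. The modules over $\mathcal P^+$ form a tensor subcategory $\mathcal U_e^+$, and $\mathcal U_e=\mathcal U_e^+\boxtimes\operatorname{sVec}$.

In Step 3 of the proof of Proposition 2.1, the whole algebra $\mathbb E_e(P,P)$ is now even. So the regular blocks of $\mathcal U_e^+$ are categories of ungraded $\kappa_e$-modules. The other claims follow from (c) and (d). $\square$

## 5. Applications

### 5.1. Coherent sheaves and canonical bases

**5.1.1. Corollary.** *(a) The regular blocks of $\mathcal U_e$ do not depend on $\ell$. They have a graded version whose bounded derived category is $D^b(\operatorname{Coh}^{\mathbb G_m}\tilde S)$.*

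*(b) Up to tensoring with $\Pi$, a regular block has $\dim H^*(\mathcal B_e)$ simple objects. They correspond to Lusztig's canonical basis in the K-theory of $\mathcal B_e$. Up to parity, the Cartan matrix has the entries $\sum_n\dim\operatorname{Ext}^n_{\mathcal A_e}(L_i,L_j)$.*

*(c) Every indecomposable projective object in a regular block has Loewy length $2\dim\mathcal B_e+1$.*

*Proof.* Apply Theorem 1.5.1(b). Part (a) is the derived Koszul duality of [BGS, Theorem 2.12.6], combined with (S1). Part (b) follows from the identification of the $L_i$ with the canonical basis in [BM, 5.3]. For (c), note that $\kappa_e$ is generated in degree 1 over its degree zero part, and that by Serre duality each of its indecomposable projectives has top degree $2\dim\mathcal B_e$. $\square$

For $e=0$, part (a) is the description of the small quantum group that follows from [ABG].

### 5.2. Morphisms of tilting modules

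The group $Z$ acts on the morphism spaces of $\mathcal T_e$. The next statement shows that its invariants come from the quantum group itself. It is the link between $\mathcal U_e$ and the quotients of $\operatorname{Tilt}$ by tensor ideals considered in [CEO] and [OU].

**5.2.1. Proposition.** *For $T\in\operatorname{Tilt}$ and $P\in\mathcal J$, the map $\operatorname{Hom}_U(T,P)\to\operatorname{Hom}_{\mathcal T_e}(T,P)^Z$ is surjective.*

*Proof.* By duality we may assume that $T=\mathbf 1$ and $P=T_w$ with $\mathbb O_w=\mathbb O$. The two actions of $\mathcal O(\mathcal N)$ agree on $\mathbb E(\mathbf 1,T_w)$, because they agree on $\mathbf 1$. So $\mathbb E_e(\mathbf 1,T_w)$ is the multiplicity space of $L_0$ in $E_w|_{\tilde S}$, with its natural action of $Z$.

By (S2), this space is either zero or an irreducible representation of $Z$, and in the second case it determines $w$. Thus there is at most one $w$ for which it has invariants, and for that $w$ it is one dimensional.

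For any $y$ with $\mathbb O_y=\mathbb O$, the coevaluation $\mathbf 1\to T_y^*\otimes T_y$ is $U$-linear and nonzero in $\mathcal T_e$. One of its components is therefore a nonzero invariant vector, and it spans this line. $\square$

**5.2.2. Examples.** (1) Let $e=0$. Then $S=\mathcal N$, and the morphisms between tilting modules in $\mathcal T_e$ are the $u$-linear maps. The ideal $\mathcal J$ contains the projective $U$-modules. By 3.1(b), every object of $\mathcal P^+$ is a summand of a tensor multiple of one of them. So $\mathcal P^+$ is the category of projective $u$-modules, and $\mathcal U_0^+=\operatorname{Rep}u$.

(2) Let $e$ be regular. Then $S$ is a point, $Z$ is trivial and $\mathcal J=\operatorname{Tilt}$. The unit object is projective, so $\mathcal U_e^+$ is semisimple. By Proposition 5.2.1, the functor $\operatorname{Tilt}\to\mathcal U_e^+$ is full, and hence also essentially surjective. It is therefore the semisimplification functor, and $\mathcal U_e^+$ is the Verlinde category.

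### 5.3. Topological field theories

A modular tensor category gives invariants of 3-manifolds and projective representations of mapping class groups [Ly], as well as a three dimensional topological field theory [DGGPR]. By Theorem 1.5.1(e), we obtain such a theory for every even nilpotent orbit of every simple Lie algebra. The category $\mathcal U_e^+$ is semisimple only for the regular orbit, since its cohomology ring is $\mathcal O(S)$.

## Appendix A. Two actions of functions on the nilpotent cone

We prove Proposition 1.4.2. On the spaces (1), let $\alpha$ be the action of $\mathcal O(\mathcal N)$ by multiplication by functions, and let $\beta$ be the action by tensor product. Both are central, $G$-equivariant and compatible with the grading by $n$. They agree on the object $\mathbf 1$.

### A.1. Lemma

*For every $\mathcal F'$ and every $\xi\in\mathfrak g^*$, the element $\gamma(\xi)=\alpha(\xi)-\beta(\xi)$ of $\mathbb E(\Phi\mathcal F',\Phi\mathcal F')$ is nilpotent.*

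*Proof.* First consider a line bundle $\mathcal O(\lambda)$. By (1),
$$\mathbb E^2(\Phi\mathcal O(\lambda),\Phi\mathcal O(\lambda))=\mathfrak g^*,$$
which is an irreducible $G$-module. So $\beta(\xi)=c_\lambda\,\alpha(\xi)$ on this object, for a scalar $c_\lambda$, and $c_0=1$.

If $\mu-\lambda$ is dominant, then $\operatorname{Hom}(\mathcal O(\lambda),\mathcal O(\mu))$ is a nonzero torsion-free $\mathcal O(\mathcal N)$-module. Centrality then gives $c_\lambda=c_\mu$. Hence $c_\lambda=1$ for all $\lambda$.

Composition with $\gamma(\xi)$ is an endomorphism of the cohomological functor $\mathcal F\mapsto\mathbb E(\Phi\mathcal F,\Phi\mathcal F')$. By centrality, it vanishes when $\mathcal F$ is a line bundle. If it is nilpotent on two terms of a triangle, it is nilpotent on the third. Graded line bundles generate the equivariant derived category, so it is nilpotent for every $\mathcal F$. Now take $\mathcal F=\mathcal F'$. $\square$

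The lemma shows that supports computed with $\alpha$ and with $\beta$ are equal. Together with (Q2), this proves 1.4.2(a).

### A.2. Proof of Proposition 1.4.2(b)

The action map $G\times S\to\mathcal N$ is smooth. Hence $G$-equivariant sheaves on $\mathcal N$ have no higher Tor with $\mathcal O(S)$. By base change, the restrictions to $S$ of the spaces (1), taken with respect to $\alpha$, are the corresponding Ext groups on $\tilde S$. It remains to compare them with the restrictions taken with respect to $\beta$.

Let $\mathcal R\subset\mathbb E(P,P)$ be the central subalgebra generated by the images of $\alpha$ and $\beta$, and put $\mathcal Y=\operatorname{Spec}\mathcal R$. The algebra $\mathbb E(P,P)$ and the modules in the statement are $G\times\mathbb G_m$-equivariant sheaves on $\mathcal Y$, where $\mathbb G_m$ acts through the grading by $n$.

We have two equivariant finite maps $\alpha,\beta:\mathcal Y\to\mathcal N$. By Lemma A.1 they agree on $\mathcal Y_{\rm red}$, and their image is $\overline{\mathbb O}$. So
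$$\mathcal Y_\alpha=\alpha^{-1}(S),\qquad \mathcal Y_\beta=\beta^{-1}(S)$$
are finite schemes with the same points, all lying over $e$.

Put $\mathfrak m=[f,\mathfrak g]$. This is a $\phi$-stable complement to $\mathfrak g_e$. The map $(x,s)\mapsto\exp(x)\,s$ identifies the formal neighborhood of $(0,e)$ in $\mathfrak m\times S$ with the formal neighborhood of $e$ in $\mathcal N$.

So for $y\in\mathcal Y_\alpha$ we can write uniquely $\beta(y)=\exp(x(y))\,s(y)$. Define
$$\psi:\mathcal Y_\alpha\to\mathcal Y_\beta,\qquad \psi(y)=\exp(-x(y))\,y .$$
The same construction, with $\alpha$ and $\beta$ exchanged, gives the inverse map.

The $G$-equivariant structure now identifies the restriction to $\mathcal Y_\alpha$ of each of our sheaves with the pull-back under $\psi$ of its restriction to $\mathcal Y_\beta$. These identifications respect the algebra and module structures. They preserve $G$-invariant sections, such as the projectors to the summands, and they preserve the parity. They also preserve the slice degree, because the whole construction is equivariant for the action of $\mathbb G_m$ that defines it. $\square$
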